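\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{conj}{Conjecture}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
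\numberwithin{equation}{section}

\title[K-stability of Fano complete intersections]{Multiplier ideals and K-stability of Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth Fano complete intersection of dimension $n$ and index $r$ is uniformly K-stable when $n\ge 20r$, whatever its codimension and multidegree. The proof rests on a Lefschetz type theorem for non-klt loci. We also obtain, in every dimension, the optimal lower bound for the local $\delta$-invariant of an ample line bundle in terms of its volume and Seshadri constant.
\end{abstract}

\maketitle

\section{Introduction}

A uniformly K-stable Fano manifold carries a K\"ahler-Einstein metric \cite{CDS15,Tia15}, and uniform K-stability amounts to the inequality $\delta(-K_X)>1$ for the stability threshold (see Section \ref{sec:delta}). Abban and Zhuang \cite{AZ22,AZ23} estimate this threshold by adjunction, ending with a Seshadri constant on a complete intersection surface. In this way they show that a smooth hypersurface of Fano index $r\ge 3$ and dimension $n\ge r^3$ is uniformly K-stable \cite[Theorem 4.1]{AZ23}.

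Their estimate for the hyperplane class $L$ is never larger than $(n+1)/\sqrt{(L^n)}$. It therefore says little about Fano complete intersections of large codimension, whose degree can be as large as $2^n$. In this article we prove an estimate that does not involve the degree. It says that, in codimension less than half the dimension, divisors on a smooth complete intersection behave much as they do on projective space.

\begin{mthm}[Theorem \ref{thm:lefschetz}]\label{main:lefschetz}
Let $X\subseteq\bP^N$ be a smooth complete intersection of dimension $n$ with hyperplane class $L$, and let $1\le j<n/2$.
\begin{enumerate}
\item If $B\sim_\bQ\lambda L$ is an effective $\bQ$-divisor and the non-klt locus of $(X,B)$ has codimension $j$, then $\lambda\ge j$.
\item Every subvariety $Z\subseteq X$ of codimension $j$ satisfies $\delta_Z(L)\ge \frac25(n+1)$.
\end{enumerate}
\end{mthm}

Our main application is to the following conjecture; see \cite[Conjectures 1.1 and 1.2]{CDG26}.

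\begin{conj}
Apart from projective spaces and quadrics, all smooth Fano complete intersections are K-stable.
\end{conj}

Campo, DeVleming and Duarte Guerreiro \cite{CDG26} prove this for the general member of each family. For arbitrary smooth members, most of the literature concerns hypersurfaces. Besides the range $n\ge r^3$, it covers index one \cite{Fuj19a} and index two \cite{AZ22}. Recently K.~Liu and H.~Xu \cite{LX26} treated quartics and the range $n\ge 2r-4$; we refer to their paper for the proofs for cubics as well. In higher codimension the known cases include intersections of two quadrics \cite{AGP06}, threefolds \cite{Zhu20,AZ23}, complete intersections of index one and codimension at most $n/10$ \cite{Zhu20}, and a class containing the index one hypersurfaces in quadrics \cite{Hu26}. We extend the theorem of Abban and Zhuang to all complete intersections, with a linear bound in place of the cubic one.

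\begin{mthm}[Theorem \ref{thm:ci}]\label{main:ci}
Let $X\subseteq\bP^N$ be a smooth Fano complete intersection of dimension $n\ge 20$ and Fano index $r$. Then
\[
\delta(-K_X)>\frac{n}{20r}.
\]
In particular, if $n\ge 20r$, then $X$ is uniformly K-stable and admits a K\"ahler-Einstein metric.
\end{mthm}

The point is that nothing is assumed about the number or the degrees of the equations. For example, every smooth intersection of $c$ quadrics in $\bP^{2c+r-1}$ is uniformly K-stable once $c\ge 19r+1$. For hypersurfaces, the constant in \cite{LX26} is better than ours. A hyperplane section shows that $\delta(-K_X)\le (n+1)/r$, so Theorem \ref{main:ci} determines the stability threshold up to a universal factor. It falls short of the full conjecture: we do not prove K-stability when $r>n/20$.

To deduce Theorem \ref{main:ci} from Theorem \ref{main:lefschetz} we follow the method of Zhuang \cite{Zhu20}, which builds on \cite{Puk02,dFEM03}: restrict to a linear section on which the non-klt locus is finite, and compare two estimates for the colength of a multiplier ideal. In those works the dimension of the bad locus is controlled by multiplicity bounds \cite{Puk02,Suz17}, which hold along subvarieties whose dimension is at least the codimension of $X$. Theorem \ref{main:lefschetz} takes the place of these bounds.

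Our last result is independent of the others. The Seshadri estimate of \cite{AZ23} requires a suitable surface cut out by members of $|L|$. We show that one can use the Seshadri constant on $X$ itself, with no assumption on $|L|$.

\begin{mthm}[Theorem \ref{thm:seshadri}]\label{main:seshadri}
For an ample line bundle $L$ on a projective variety $X$ of dimension $n\ge 2$ and a smooth point $x\in X$, we have
\[
\delta_x(L)\ge \frac{n+1}{(L^n)}\cdot\varepsilon_x(L)^{n-1}.
\]
This bound is sharp in every dimension.
\end{mthm}

For $n=2$ this is the inequality of \cite[Lemma 3.2]{AZ23}, from which the estimate of that paper is derived by adjunction.

\subsection{Structure of the paper}
Section \ref{sec:pre} recalls what we need about stability thresholds and multiplier ideals. Theorem \ref{main:lefschetz} is proved in Section \ref{sec:lefschetz} and applied to K-stability in Section \ref{sec:ci}. Section \ref{sec:seshadri} contains the proof of Theorem \ref{main:seshadri}.

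\section{Preliminary}\label{sec:pre}

\subsection{Notation and conventions}
The ground field is $\bC$. Ambient varieties are normal and projective, and subvarieties are irreducible. We follow \cite{KM98} for singularities of pairs. The log discrepancy of a prime divisor $E$ over $X$ is $A_X(E)$, and the non-klt locus of a pair is $\Nklt(X,B)$. The codimension of a closed subset is the smallest codimension of its components.

Let $X\subseteq\bP^N$ be a smooth complete intersection of dimension $n$ and multidegree $(d_1,\dots,d_c)$. We may and do assume that all $d_a\ge2$. We write $L$ for the hyperplane class and put $r=N+1-\sum d_a$, so that
\begin{equation}\label{eq:index}
K_X\sim -rL,\qquad \sum_{a=1}^c(d_a-1)=n+1-r.
\end{equation}
Since we will pass to linear sections, we allow $r\le 0$ unless $X$ is said to be Fano.

\subsection{Stability thresholds}\label{sec:delta}
Let $L$ be an ample line bundle on a variety $X$ of dimension $n$, and let $N_m=h^0(X,mL)$. A basis $s_1,\dots,s_{N_m}$ of $H^0(X,mL)$ gives an \emph{$m$-basis type divisor}
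\[
D=\frac1{mN_m}\sum_{i=1}^{N_m}\{s_i=0\}\sim_\bQ L .
\]
For a prime divisor $E$ over $X$, let $S_m(L;E)$ be the maximum of $\ord_E D$ over all such $D$. The maximum is attained when the basis is \emph{compatible} with $E$, meaning that each subspace $\{s\mid \ord_E s\ge t\}$ is spanned by a part of the basis. Any two filtrations of $H^0(X,mL)$ have a common compatible basis \cite[Lemma 3.1]{AZ22}.

By \cite[Section 3]{BJ20}, the numbers $S_m(L;E)$ converge to
\[
S(L;E)=\frac1{(L^n)}\int_0^\infty\vol(L-tE)\,\rd t,
\]
and $S_m(L;E)\le (n+1)S(L;E)$ for all $m$. Moreover, by \cite[Corollary 3.6]{BJ20}, for every $\epsilon>0$ there is an integer $m_0$, independent of $E$, such that
\begin{equation}\label{eq:uniform}
S_m(L;E)\le(1+\epsilon)S(L;E)\qquad\text{for all } m\ge m_0.
\end{equation}
The integral formula shows that
\begin{equation}\label{eq:S-divisor}
S(L;H)=\frac1{a(n+1)}\qquad\text{for a prime divisor } H\in|aL|.
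\end{equation}

For a subvariety $Z$ that meets the smooth locus of $X$, the local stability threshold is
\[
\delta_Z(L)=\inf_E\frac{A_X(E)}{S(L;E)},
\]
where $E$ runs over the divisors whose center contains $Z$. When $X$ is smooth, $\delta(L)$ is the same infimum over all $E$. A Fano manifold $X$ is uniformly K-stable exactly when $\delta(-K_X)>1$ \cite{Li17,Fuj19b,FO18,BJ20}. Note that $\delta(rL)=\delta(L)/r$ for $r>0$.

\begin{lem}\label{lem:klt-codim}
Assume that $X$ is smooth and that $\delta_Z(L)\ge\mu$ for all subvarieties $Z$ of codimension at most $j$. Let $0<\lambda<\mu$. Then for $m\gg0$ and every $m$-basis type divisor $D$, the set $\Nklt(X,\lambda D)$ has no component of codimension at most $j$.
\end{lem}

\begin{proof}
Choose $\epsilon>0$ with $\lambda(1+\epsilon)<\mu$, and let $m\ge m_0$ as in \eqref{eq:uniform}. If the center of $E$ has codimension at most $j$, then $\lambda\ord_E D<\mu S(L;E)\le A_X(E)$.
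\end{proof}

The next lemma is a form of the adjunction inequality of Abban and Zhuang \cite[Lemma 4.6]{AZ22}. We recall their argument, as we need it along subvarieties.

\begin{lem}\label{lem:adjunction}
Let $X$ be a smooth complete intersection of dimension $n\ge2$, let $H\subseteq X$ be a smooth hyperplane section, and let $Z\subsetneq H$ be a subvariety. Then
\[
\frac{\delta_Z(L)}{n+1}\ge\min\left\{1,\frac{\delta_Z(L|_H)}{n}\right\}.
\]
\end{lem}

\begin{proof}
Let $\theta>0$ be a rational number smaller than the right hand side, and let $E$ be a divisor over $X$ whose center contains $Z$. Take an $m$-basis type divisor $D_m$ compatible with both $E$ and $H$. Write $D_m=a_mH+\Gamma_m$ with $H\not\subseteq\Supp\Gamma_m$. By \eqref{eq:S-divisor}, $a_m\to\frac1{n+1}$.

The restriction maps $H^0(X,iL)\to H^0(H,iL|_H)$ are surjective. Hence the basis elements of order $m-i$ along $H$, divided by the corresponding power of the equation of $H$, restrict to a basis of $H^0(H,iL|_H)$. Thus
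\[
\Gamma_m|_H=\sum_{i=1}^m c_{m,i}D'_{m,i},\qquad c_{m,i}=\frac{i\cdot h^0(H,iL|_H)}{mN_m},
\]
where $D'_{m,i}$ is an $i$-basis type divisor of $L|_H$. As $m\to\infty$, we have $\sum_i c_{m,i}=1-a_m\to\frac n{n+1}$, and $c_{m,i}\to0$ for each fixed $i$. Using \eqref{eq:uniform} for large $i$, and the bound $S_i\le nS$ on $H$ for the remaining $i$, we get
\[
\ord_F(\Gamma_m|_H)\le\Big(\frac n{n+1}+o(1)\Big)S(L|_H;F)
\]
uniformly in the divisor $F$ over $H$.

Since $\theta n<\delta_Z(L|_H)$, the pair $(H,\theta(n+1)\Gamma_m|_H)$ is klt at the generic point of $Z$ for $m\gg0$. By inversion of adjunction \cite[Theorem 5.50]{KM98}, $(X,H+\theta(n+1)\Gamma_m)$ is lc there. As $\theta(n+1)a_m<1$ for $m\gg0$, so is $(X,\theta(n+1)D_m)$. Therefore $A_X(E)\ge\theta(n+1)S_m(L;E)$, and we let $m\to\infty$.
\end{proof}

\subsection{Multiplier ideals}\label{sec:multiplier}
Let $X$ be smooth and let $B$ be an effective $\bQ$-divisor. The multiplier ideal $\cJ(X,B)$ consists of the functions $g$ with $\ord_E g>\ord_E B-A_X(E)$ for all $E$. Its zero set is $\Nklt(X,B)$. We use the following facts; see \cite[Sections 9.4 and 9.5]{Laz04} for the first two.
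\begin{enumerate}
\item \emph{Nadel vanishing.} If $M$ is Cartier and $M-K_X-B$ is ample, then $H^q(X,\cJ(X,B)\otimes\cO_X(M))=0$ for $q>0$.
\item \emph{Restriction.} If $Y\not\subseteq\Supp B$ is a smooth subvariety, then
\[
\cJ(Y,B|_Y)\subseteq\cJ(X,B)\cdot\cO_Y.
\]
For a general member $Y$ of a linear system, equality holds away from the base locus.
\item \emph{Colength} \cite[Theorem 1.1]{dFEM04}. If $x$ is a smooth point of a $p$-dimensional variety $Y$ and $\fa\subsetneq\cO_{Y,x}$ is an ideal of finite colength, then
\begin{equation}\label{eq:dFEM}
\ell(\cO_{Y,x}/\fa)\ge\frac{p^p}{p!\cdot\lct_x(\fa)^p}.
\end{equation}
\end{enumerate}

\section{Non-klt loci and stability thresholds}\label{sec:lefschetz}

This section is devoted to the following result. It does not require $X$ to be Fano, and this is used in the proof.

\begin{thm}\label{thm:lefschetz}
Let $X\subseteq\bP^N$ be a smooth complete intersection of dimension $n$, and let $1\le j<n/2$.
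\begin{enumerate}
\item If $B\sim_\bQ\lambda L$ is effective and $\Nklt(X,B)$ has codimension $j$, then $\lambda\ge j$.
\item Every subvariety $Z\subseteq X$ of codimension $j$ satisfies $\delta_Z(L)\ge\frac25(n+1)$.
\end{enumerate}
\end{thm}

For the first part, we play Nadel vanishing against a nonvanishing statement that holds for every subscheme of $X$. The latter comes from the Hodge class of the polarization, together with the Koszul resolution that is classically used to compute the cohomology of twisted forms on complete intersections.

\begin{lem}\label{lem:nonvanishing}
Let $W\subseteq X$ be a nonempty closed subscheme of dimension $k$, and put $j=n-k$. Then there are integers $0\le i\le j$ and $m\ge j+i-r$ such that
\[
H^{k-i}(W,\cO_W(m))\ne0.
\]
\end{lem}

\begin{proof}
Put $\cV=\cO_X(1)^{\oplus(N+1)}$ and $\cN=\bigoplus_a\cO_X(d_a)$. Because $X$ is smooth, the Jacobian matrix of its equations defines a surjection $\cV\to\cN$. Let $\cE$ be the kernel. The Euler sequence and the normal bundle sequence give an exact sequence
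\[
0\to\cO_X\to\cE\to T_X\to0.
\]
In particular there is a surjection
\begin{equation}\label{eq:surjection}
(\wedge^j\cE)(-r)\longrightarrow\wedge^jT_X\otimes\omega_X\cong\Omega_X^k .
\end{equation}

Let $W'$ be a resolution of a $k$-dimensional component of $W_{\rm red}$. The pullback map on Hodge cohomology factors as
\[
H^k(X,\Omega_X^k)\to H^k(W,\Omega_X^k|_W)\to H^k(W',\Omega^k_{W'}).
\]
The image of $c_1(L)^k$ is nonzero, since $(L^k\cdot W')>0$. So the middle group is nonzero. As $\dim W=k$, the functor $H^k(W,-)$ is right exact on coherent sheaves, and \eqref{eq:surjection} yields
\begin{equation}\label{eq:top}
H^k\big(W,(\wedge^j\cE)(-r)|_W\big)\ne0.
\end{equation}

Now consider the exact Koszul complex of the surjection $\cV\to\cN$:
\[
0\to\wedge^j\cE\to\wedge^j\cV\to\wedge^{j-1}\cV\otimes\cN\to\cdots\to\Sym^j\cN\to0 .
\]
Its terms are vector bundles, so it stays exact after twisting by $\cO_X(-r)$ and restricting to $W$. By \eqref{eq:top} and the hypercohomology spectral sequence, there is some $0\le i\le j$ with
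\[
H^{k-i}\big(W,(\wedge^{j-i}\cV\otimes\Sym^i\cN)(-r)|_W\big)\ne0.
\]
Since all $d_a\ge2$, this bundle is a direct sum of line bundles $\cO_W(m)$ with $m\ge(j-i)+2i-r$.
\end{proof}

The second part of the theorem will follow from the first, applied to basis type divisors. On $X$ itself this would only give a bound of size $j$. We therefore cut $X$ down to the smallest dimension in which the first part still applies, and use Lemma \ref{lem:adjunction} to return to $X$.

\begin{proof}[Proof of Theorem \ref{thm:lefschetz}]
(1) Let $W$ be the subscheme defined by $\cJ=\cJ(X,B)$. It has dimension $k=n-j>j$. Suppose that $\lambda<j$, and let $m\ge j-r$. By \eqref{eq:index}, both $mL-K_X$ and $mL-K_X-B$ are ample. By Kodaira and Nadel vanishing, $\cO_X(m)$ and $\cJ(m)$ have no higher cohomology. Hence
\[
H^q(W,\cO_W(m))=0\qquad\text{for all } q>0,\ m\ge j-r.
\]
This contradicts Lemma \ref{lem:nonvanishing}, because $k-i\ge k-j>0$ for all $i\le j$.

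(2) We treat all smooth complete intersections together, by induction on $j$ and, for fixed $j$, on $n$. If $j=1$, then $n\ge3$, so $Z\in|aL|$ for some $a\ge1$ by the Lefschetz theorem. By \eqref{eq:S-divisor}, $\delta_Z(L)=a(n+1)$. From now on let $j\ge2$.

Assume first that $n=2j+1$. If the statement fails, there are a divisor $E$ whose center contains $Z$ and a rational number $\lambda<\frac25(n+1)$ with
\[
A_X(E)<\lambda S(L;E).
\]
Choose a smooth hyperplane section $H$ not containing $Z$, so that $\ord_EH=0$. Let $D_m=a_mH+\Gamma_m$ be an $m$-basis type divisor compatible with both $E$ and $H$, where $a_m=S_m(L;H)\to\frac1{n+1}$. Set $B_m=\lambda\Gamma_m$ and take $m\gg0$.

Since $\ord_EB_m=\lambda S_m(L;E)>A_X(E)$, the set $\Nklt(X,B_m)$ contains $Z$. It is contained in $\Nklt(X,\lambda D_m)$, which has no component of codimension less than $j$, by the induction hypothesis and Lemma \ref{lem:klt-codim}. So $\Nklt(X,B_m)$ has codimension exactly $j$. Part (1) gives $\lambda(1-a_m)\ge j$, and in the limit
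\[
j\le\frac{\lambda n}{n+1}<\frac25(2j+1).
\]
This is impossible for $j\ge2$.

Finally assume that $n>2j+1$. Let $H$ be a general hyperplane section and let $Z'$ be a component of $Z\cap H$. Then $Z'$ has codimension $j<(n-1)/2$ in $H$, so $\delta_{Z'}(L|_H)\ge\frac25n$ by induction on $n$. Since $Z'\subseteq Z$, Lemma \ref{lem:adjunction} gives
\[
\delta_Z(L)\ge\delta_{Z'}(L)\ge\tfrac25(n+1).\qedhere
\]
\end{proof}

\begin{rem}
The bound in part (1) is sharp. Let $Z$ be a general linear section of codimension $j$, and let $H_1,\dots,H_M$ be general hyperplane sections containing $Z$, with $M>j$. Then $\frac jM\sum H_i\sim_\bQ jL$ has non-klt locus $Z$. We do not claim that the constant $\frac25$ in part (2) is optimal, but by \eqref{eq:S-divisor} it cannot be replaced by a number larger than $1$.
\end{rem}

\section{Fano complete intersections}\label{sec:ci}

We now apply Theorem \ref{thm:lefschetz} to K-stability.

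\begin{thm}\label{thm:ci}
Let $X\subseteq\bP^N$ be a smooth Fano complete intersection of dimension $n\ge20$ and Fano index $r$. Then $\delta(L)>n/20$. In particular, $X$ is uniformly K-stable if $n\ge20r$.
\end{thm}

It remains to deal with centers of dimension at most $n/2$. The next lemma, modeled on the argument of \cite{Zhu20}, bounds the loss at such centers by one value of a Hilbert function. Throughout this section we put
\[
k=\lfloor n/2\rfloor,\qquad p=n-k,\qquad t=k-r+\big\lceil\tfrac25(n+1)\big\rceil .
\]
We write $h(m)=h^0(Y,\cO_Y(m))$, where $Y\subseteq X$ is a linear section of dimension $p$. This function does not depend on the choice of $Y$.

\begin{lem}\label{lem:colength}
For any smooth complete intersection $X$ of dimension $n\ge3$,
\[
\delta(L)\ge\frac{2(n+1)}{5\kappa_0},\qquad\text{where}\quad
\kappa_0=1+\Big(\frac{p!\cdot h(t)}{p^p}\Big)^{1/p}.
\]
\end{lem}

\begin{proof}
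Fix rational numbers $0<\lambda<\frac25(n+1)$ and $\kappa>\kappa_0$. By Theorem \ref{thm:lefschetz}(2) and Lemma \ref{lem:klt-codim}, for $m\gg0$ and every $m$-basis type divisor $D$, the divisor $B=\lambda D$ satisfies
\[
\dim\Nklt(X,B)\le k.
\]
We claim that $(X,\frac1\kappa B)$ is klt. Granting this, we have $A_X(E)>\frac\lambda\kappa S_m(L;E)$ for all $E$ and all $m\gg0$. Hence $\delta(L)\ge\lambda/\kappa$, and the lemma follows.

Suppose that $(X,\frac1\kappa B)$ is not klt at a point $x$. Let $Y$ be the intersection of $X$ with $k$ general hyperplanes through $x$. It is a smooth complete intersection of dimension $p$, it is not contained in $\Supp B$, and it meets $\Nklt(X,B)$ in a finite set. By the restriction property in Section \ref{sec:multiplier}, the ideal $\cJ=\cJ(Y,B|_Y)$ has a finite zero set, and $(Y,\frac1\kappa B|_Y)$ is not klt at $x$.

Choose a divisor $F$ over $Y$ whose center contains $x$ and with $\ord_F(B|_Y)\ge\kappa A_Y(F)$. Its center lies in the zero set of $\cJ$, so it equals $x$. By the definition of $\cJ$,
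\[
\ord_F\cJ>\ord_F(B|_Y)-A_Y(F)\ge(\kappa-1)A_Y(F).
\]
Thus $\lct_x(\cJ)<\frac1{\kappa-1}$, and \eqref{eq:dFEM} gives
\[
\ell(\cO_Y/\cJ)\ge\frac{p^p}{p!}(\kappa-1)^p>h(t).
\]

On the other hand, $K_Y+B|_Y\sim_\bQ(k-r+\lambda)L|_Y$ and $t>k-r+\lambda$. By Nadel vanishing, $H^1(Y,\cJ(t))=0$. So $H^0(Y,\cO_Y(t))$ surjects onto $H^0(Y,(\cO_Y/\cJ)(t))$, and $\ell(\cO_Y/\cJ)\le h(t)$. This contradiction proves the claim.
\end{proof}

The Fano condition enters only through the following estimate.

\begin{lem}\label{lem:hilbert}
If $r\ge1$ and $n\ge20$, then $h(t)<4^n$.
\end{lem}

\begin{proof}
We may assume that $t\ge0$. For $0<z<1$, the Hilbert series of $Y$ satisfies
\[
\sum_{m\ge0}h(m)z^m=\frac{\prod_a(1+z+\dots+z^{d_a-1})}{(1-z)^{p+1}}\le\frac{(1+z)^n}{(1-z)^{p+1}},
\]
because $1+z+\dots+z^{d-1}\le(1+z)^{d-1}$ and $\sum(d_a-1)\le n$ by \eqref{eq:index}. Take $z=\frac12$. As $h$ is nondecreasing, the left hand side is at least $2^{1-t}h(t)$. Hence $h(t)\le2^{t+p}(3/2)^n$. Moreover
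\[
t+p=n-r+\Big\lceil\frac{2n+2}5\Big\rceil\le n-1+\frac{2n+6}5=n+\frac{2n+1}5 .
\]
It follows that $h(t)\le 2^{(2n+1)/5}\cdot3^n$, that is, $h(t)^5\le2\cdot972^n$. Finally $\frac{1024}{972}>1+\frac1{20}$, so $(1024/972)^n>1+\frac n{20}\ge2$. Therefore $h(t)^5<1024^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
We have $p\ge n/2\ge10$. We first check that
\begin{equation}\label{eq:numerical}
\Big(\frac{16}7\Big)^p<\frac32\cdot\frac{p^p}{p!}\qquad\text{for all } p\ge10 .
\end{equation}
For $p=10$ the left hand side is less than $3900$ and the right hand side is more than $4100$. When $p$ increases by one, the left hand side is multiplied by $\frac{16}7$, and the right hand side by $(1+\frac1p)^p\ge(1.1)^{10}>\frac52$. This proves \eqref{eq:numerical}.

By Lemma \ref{lem:hilbert}, $h(t)<16^p$. Since $(1+\frac1n)^p\ge1+\frac pn\ge\frac32$, we deduce from \eqref{eq:numerical} that
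\[
\frac{p!\cdot h(t)}{p^p}<\frac32\cdot7^p\le\Big(7+\frac7n\Big)^p .
\]
So $\kappa_0<8+\frac7n<\frac{8(n+1)}n$, and Lemma \ref{lem:colength} gives
\[
\delta(L)\ge\frac{2(n+1)}{5\kappa_0}>\frac n{20}.
\]
Hence $\delta(-K_X)=\delta(L)/r>n/(20r)$. If $n\ge20r$, then $\delta(-K_X)>1$ and $X$ is uniformly K-stable.
\end{proof}

\section{Seshadri constants}\label{sec:seshadri}

Let $L$ be an ample line bundle on $X$, let $x\in X$ be a smooth point, and let $s(mL;x)$ be the largest order of jets that $|mL|$ separates at $x$. By a theorem of Demailly (see \cite[Theorem 5.1.17]{Laz04}), the Seshadri constant is given by
\begin{equation}\label{eq:jets}
\varepsilon_x(L)=\lim_{m\to\infty}\frac{s(mL;x)}m .
\end{equation}

\begin{thm}\label{thm:seshadri}
If $n=\dim X\ge2$, then
\[
\delta_x(L)\ge\frac{n+1}{(L^n)}\cdot\varepsilon_x(L)^{n-1}.
\]
For all positive integers $a\ge b$, equality is attained by an example with $\varepsilon_x(L)=b$ and $(L^n)=ab^{n-1}$.
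\end{thm}

The proof for surfaces in \cite{AZ23} uses Zariski decompositions. We work instead with an infinitesimal Okounkov body. The simplex below is the one that appears in the work of K\"uronya and Lozovanu \cite{KL17}; see \cite{CFST26} for other applications of convex geometry to lower bounds for stability thresholds. We need the following inequality \cite[Lemma 3.4]{AZ23}: if $g$ is a bounded nonnegative concave function on $[0,T)$ with $g(0)>0$, then
\begin{equation}\label{eq:concave}
g(0)^{n-1}\int_0^Tu\,g(u)^{n-1}\rd u\le\frac n{n+1}\Big(\int_0^Tg(u)^{n-1}\rd u\Big)^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:seshadri}]
Put $\varepsilon=\varepsilon_x(L)$. Fix local coordinates $z_1,\dots,z_n$ at $x$ and a local trivialization of $L$. Order $\bN^n$ first by total degree and then lexicographically. For a nonzero section $s$ of $mL$, let $\nu(s)\in\bN^n$ be the smallest exponent in its Taylor expansion. After the unimodular change $\alpha\mapsto(|\alpha|,\alpha_1,\dots,\alpha_{n-1})$, this is the valuation of a flag on the blowup of $x$. Let $\Delta\subseteq\bR^n_{\ge0}$ be the closure of the set of all $\nu(s)/m$. By the theory of Okounkov bodies (see \cite{LM09} and \cite[Section 2]{BJ20}), $\Delta$ is a convex body of volume $(L^n)/n!$. Furthermore, $\nu/m$ takes exactly $N_m$ values on $H^0(X,mL)\setminus\{0\}$, and their average $\beta^{(m)}$ converges to the barycenter $\beta=(\beta_1,\dots,\beta_n)$ of $\Delta$.

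We first show that
\begin{equation}\label{eq:barycenter}
\delta_x(L)\ge\frac1{\max_i\beta_i}.
\end{equation}
Let $E$ be a divisor whose center contains $x$. Choose a basis of $H^0(X,mL)$ compatible with $E$ and with the filtration defined by $\nu$, and let $f$ be the product of its elements. Then $\ord_Ef=mN_mS_m(L;E)$ and $\nu(f)=mN_m\beta^{(m)}$. Give $z_i$ the weight $1+\eta^i$, where $\eta>0$ is small and rational. Then $z^{\nu(f)}$ is the unique monomial of lowest weight in $f$, so weighted rescalings of $f$ converge to a multiple of it. By the semicontinuity of log canonical thresholds \cite{DK01},
\[
\frac{A_X(E)}{\ord_Ef}\ge\lct_x(f)\ge\lct_0(z^{\nu(f)})=\frac1{mN_m\max_i\beta_i^{(m)}}.
\]
Multiplying by $mN_m$ and letting $m\to\infty$ gives \eqref{eq:barycenter}.

By \eqref{eq:jets}, $\Delta$ contains the simplex $\{y\in\bR^n_{\ge0}\mid\sum y_i\le\varepsilon\}$. Fix $i$, and let $g(u)^{n-1}$ be the $(n-1)$-dimensional volume of $\Delta\cap\{y_i=u\}$. The function $g$ is concave on its support by the Brunn-Minkowski inequality, and $g(0)^{n-1}\ge\varepsilon^{n-1}/(n-1)!$. By \eqref{eq:concave},
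\[
\beta_i\le\frac n{n+1}\cdot\frac{\vol(\Delta)}{g(0)^{n-1}}\le\frac{(L^n)}{(n+1)\,\varepsilon^{n-1}}.
\]
Together with \eqref{eq:barycenter}, this proves the inequality.

For the examples, let $(X,L)$ be the polarized toric variety of the simplex
\[
\Big\{y\in\bR^n_{\ge0}\ \Big|\ \frac{y_1}a+\frac{y_2+\dots+y_n}b\le1\Big\},
\]
and let $x$ be the smooth fixed point given by the vertex $0$. Then $(L^n)=ab^{n-1}$ and $s(mL;x)=mb$, so $\varepsilon_x(L)=b$. The toric divisor $G=\{z_1=0\}$ contains $x$ and has $S(L;G)=\frac a{n+1}$. Hence $\delta_x(L)\le\frac{n+1}a$, and equality holds in the theorem.
\end{proof}

\end{document}
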